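# Kaletha's supercuspidal L-parameters for classical groups in odd residual characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oi and Tokimoto proved that, for odd $p$, Kaletha's explicit local Langlands correspondence agrees with that of Harris–Taylor on regular supercuspidal representations of $\mathrm{GL}_n$. We prove the corresponding theorem for unitary, symplectic and special orthogonal groups. It holds for every odd $p$ and for all of Kaletha's supercuspidal L-packets, regular or not. It identifies the parameters on the whole Weil group.

## 1. Introduction

Let $F$ be a finite extension of $\mathbb Q_p$ with $p$ odd. Let $G$ be $\mathrm{Sp}(V)$ or $\mathrm{SO}(V)$ for a space $V$ over $K=F$, or $\mathrm U(V)$ for a space $V$ over a quadratic extension $K/F$. We exclude the split $\mathrm{SO}_2$. We do not assume that $G$ is quasi-split.

The endoscopic classification [Ar, Mok, KMSW, MR, CZ, Is] attaches an L-parameter $\varphi_\pi$ to each irreducible representation $\pi$ of $G(F)$. For $\mathrm{SO}_{2n}$ it is defined up to $\mathrm O_{2n}(\mathbb C)$-conjugacy. Independently, Kaletha constructed explicit L-packets of regular supercuspidal representations [K1] and, more generally, of non-singular ones [K2].

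**Theorem 1.** *Let $\pi$ be a representation of $G(F)$ in the packet that Kaletha attaches to a parameter $\varphi$ in [K1] or [K2]. Then $\varphi_\pi$ is trivial on $\mathrm{SL}_2(\mathbb C)$ and is equivalent to $\varphi$ (under $\mathrm O_{2n}(\mathbb C)$ if $G=\mathrm{SO}_{2n}$).*

If $p$ does not divide the order of the Weyl group, this covers every discrete parameter that is trivial on $\mathrm{SL}_2(\mathbb C)$.

### Previous results

* Oi and Tokimoto [OT] proved the analogue for $\mathrm{GL}_n$ with $p$ odd. Tokimoto [To] extended it to inner forms of $\mathrm{GL}_n$.
* Oi [Oi] proved Theorem 1 for *toral* supercuspidal representations of quasi-split symplectic and special orthogonal groups, for $p$ *sufficiently large*.
* Cotner and Feng [CF] compared Kaletha's parameter with the Fargues–Scholze parameter for tame groups; it suffices that $p$ not divide the order of the Weyl group. They proved agreement *on inertia*, and on an explicit subgroup of finite index in $W_F$. They obtained full agreement in special cases, notably for maximally unramified tori and for groups that become $\mathrm{SL}_n$ over an unramified extension. Depth zero is treated in [Co]. By [DHKZ], these results transfer to $\varphi_\pi$ for unitary and special orthogonal groups. As [CF] notes, the compatibility of Kaletha's correspondence with the classical one was not known in general.
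* In terms of Stevens's construction of supercuspidal representations, Blondel, Henniart and Stevens [BHS] determined $\varphi_\pi$ for symplectic groups up to unramified twists of its constituents. Blondel and Tam [BT] removed this ambiguity for strongly ramified representations of ramified unitary groups.

Theorem 1 needs neither torality nor large $p$, and it determines the unramified twists. If the torus of $\pi$ has $k$ ramified factors, there are $2^k$ candidate parameters with the same restriction to inertia.

**Corollary 2.**

1. *Let $G$ be quasi-split and not even orthogonal. Then each of Kaletha's packets on $G(F)$ equals the packet of Arthur or Mok with the same parameter.*
2. *Let $G$ be unitary or special orthogonal, and let $\pi,\varphi$ be as in Theorem 1. Then the Fargues–Scholze parameter of $\pi$ is $\varphi$. For $\mathrm{SO}_{2n}$ this holds up to $\mathrm O_{2n}(\mathbb C)$-conjugacy, and up to $\mathrm{SO}_{2n}(\mathbb C)$-conjugacy if $p>n$.*

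We do not compare the two labellings of the members of a packet.

### Method

We detect constituents of $\varphi_\pi$ by reducibility of parabolic induction, which we study with covers. This strategy, and the idea of reading an unramified twist from two finite Hecke algebras, come from [BHS, BT]. Moving the base point of a Kim–Yu cover is an idea used in [AFMO].

Section 3 derives two necessary conditions for reducibility, one on absolute values and one on signs. The first handles the unramified factors of the torus (§4). For a ramified factor, we show root by root that the sign does not depend on the other factors (§5). This reduces the problem to a torus with one factor, where the central character determines the sign. The theorem of [OT] is used as an input.

## 2. The two parameters

Let $\Gamma\supset I\supset P_F$ be the absolute Galois, inertia and wild inertia groups of $F$. Write $k_E$ for the residue field of $E$, put $q=|k_F|$, and extend the valuation $\operatorname{val}$ of $F$ to $\overline F$. Fix an additive character $\psi$ of $F$ that is trivial on $\mathfrak p_F$ but not on $\mathcal O_F$, and put $\psi_E=\psi\circ\operatorname{Tr}_{E/F}$. The quadratic character of a cyclic group of even order is denoted $\operatorname{sgn}$. For numbers or operators, $a\sim b$ means that $a$ is a positive real multiple of $b$.

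### 2.1. Kaletha's parameter

Let $S\subset G$ be a tame elliptic maximal torus, with point $x$ in the building, and let $\vartheta$ be a character of $S(F)$. For a root $\alpha$, let $F_\alpha\supset F_{\pm\alpha}$ be the fields of definition of $\alpha$ and $\{\pm\alpha\}$. We call $\alpha$ *asymmetric* if they are equal. Otherwise $\alpha$ is *symmetric*, and is *unramified* or *ramified* according to the type of $F_\alpha/F_{\pm\alpha}$.

The jumps of the Moy–Prasad filtration of $\mathfrak g_\alpha(F_\alpha)$ form a coset $\operatorname{ord}_x\alpha$ of $\operatorname{val}(F_\alpha^\times)$, and $\operatorname{ord}_x(-\alpha)=-\operatorname{ord}_x\alpha$. Let $r_\alpha\ge0$ be the depth of $\vartheta\circ N_{F_\alpha/F}\circ\alpha^\vee$. If $r_\alpha>0$, choose $a_\alpha$ so that this character is $1+z\mapsto\psi_{F_\alpha}(a_\alpha z)$ for $\operatorname{val}z\ge r_\alpha$.

The roots with $r_\alpha=0$ define a twisted Levi subgroup $G^0$. We call $(S,\vartheta)$ *non-singular* if:

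* $I$ preserves a positive system of roots of $G^0$; and
* the depth-zero term of a Howe factorization of $\vartheta$ [K1, §3.6] is non-singular, in the sense of [DL], for the reductive quotient of $G^0$ at $x$.

Yu's original, untwisted construction [Yu, Fi] then gives a finite sum $\pi^{\rm Yu}(S,\vartheta)$ of irreducible supercuspidal representations [K2, §3].

For symmetric $\alpha$, let $\kappa_\alpha$ be the quadratic character of $F_{\pm\alpha}^\times$ attached to $F_\alpha$. For $0\ne Y\in\mathfrak g_\alpha(F_\alpha)$ with Galois conjugate $\overline Y\in\mathfrak g_{-\alpha}$, write
$$[Y,\overline Y]=c(Y)\,d\alpha^\vee(1),\qquad c(Y)\in F_{\pm\alpha}^\times .$$
The toral invariant is $\mathfrak f(\alpha)=\kappa_\alpha(c(Y))$.

Define a character $\epsilon=\prod_O\epsilon_O$ of $S(F)$, where $O$ runs over the $\Gamma\times\{\pm1\}$-orbits of roots, and define $\chi$-data, by the following table. Here $\alpha\in O$.

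| $\alpha$ | $\epsilon_O(s)$ | $\chi_\alpha$ |
|---|---|---|
| asymmetric | $\operatorname{sgn}_{k_{F_\alpha}^\times}\alpha(s)$ if $0<r_\alpha/2\in\operatorname{ord}_x\alpha$; otherwise $1$ | trivial |
| unramified | $\operatorname{sgn}_{k^1_{F_\alpha}}\alpha(s)$ if $0<r_\alpha/2\in\operatorname{ord}_x\alpha$; otherwise $1$ | unramified of order $2$ |
| ramified | $\mathfrak f(\alpha)$ if $\alpha(s)\equiv-1$; otherwise $1$ | the tame extension of $\kappa_\alpha$ satisfying (1) |

The group $k^1_{F_\alpha}$ is the norm-one subgroup, and the condition in the last row is
$$\chi_\alpha(2a_\alpha)\sim\sum_{u\in k_{F_{\pm\alpha}}}\psi_{F_{\pm\alpha}}(u^2).\tag{1}$$

Kaletha's parameter for the constituents of $\pi^{\rm Yu}(S,\vartheta)$ is
$$\varphi_{S,\vartheta}={}^Lj_\chi\circ\varphi_{\vartheta\epsilon},$$
where ${}^Lj_\chi$ is the Langlands–Shelstad embedding. This is the recipe of [K1], in the conventions of [OT, §§4, 6]. In [K2, FKS], both the twist of Yu's construction and the $\chi$-data are modified by one further sign character $\epsilon_\flat$, and the two modifications cancel [FKS, §§4.1–4.2].

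Thus every representation in Theorem 1 is a constituent of some $\pi^{\rm Yu}(S,\vartheta)$, with $(S,\vartheta)$ non-singular and $\varphi=\varphi_{S,\vartheta}$ discrete. **We fix such a pair and a constituent $\pi$.**

Let $\Phi$ and $\Phi_\pi$ be the standard representations of $\varphi_{S,\vartheta}$ and $\varphi_\pi$, restricted to $W_K$ and $W_K\times\mathrm{SL}_2(\mathbb C)$ respectively. By [GGP, §8], it suffices to prove $\Phi_\pi\cong\Phi\boxtimes1$.

Both representations are conjugate-self-dual, with a sign that depends only on $G$. An irreducible representation $\Psi$ of $W_K$ has *good parity* if it is conjugate-self-dual with this sign. Discreteness says that $\Phi$ is a multiplicity-free sum of representations of good parity. We write $\Psi\subset\Phi_\pi$ for $\Psi\boxtimes1\subset\Phi_\pi$.

### 2.2. The torus and the representation $\Phi$

Up to an $S$-fixed line in the odd orthogonal case, $V$ is an orthogonal sum of spaces $V_j$. Each $V_j$ is a line over a tame extension $E_j\supset K$. The field $E_j$ has a nontrivial involution $z\mapsto\bar z$, with fixed field $E_j^+$, and $S(F)=\prod_jE_j^1$. We call the index $j$ *ramified* or *unramified* according to the type of $E_j/E_j^+$.

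The nonzero weights of $S$ on $V\otimes_F\overline F$ form the sets $\Lambda_j=\operatorname{Hom}_F(E_j,\overline F)$. Composition with the involution is $\lambda\mapsto-\lambda$. So $j$ is ramified exactly when $-\lambda\in I\lambda$ for $\lambda\in\Lambda_j$. Every root is a difference $\lambda-\nu$ of weights that agree on $K$. Let $\lambda^\vee$ be the cocharacter with $\langle\pm\lambda,\lambda^\vee\rangle=\pm1$ that is orthogonal to all other weights.

The *wild character* of $\lambda\in\Lambda_j$ is the restriction to $P_F$ of the character of $W_{\lambda(E_j)}$ given by $\lambda(z)\mapsto\vartheta(z/\bar z)$. The zero weight has trivial wild character. Since $p$ is odd, $r_{\lambda-\nu}=0$ exactly when $\lambda$ and $\nu$ have the same wild character.

Hence $G^0$ is a product of unitary groups and, if $K=F$, the classical group of the subspace $V_0$ with trivial wild character. Each unitary factor acts on a sum of spaces $V_j$. It is a unitary group over the field of definition $L$ of their wild character, where $K\subset L\subset E_j$.

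Because $I$ preserves a positive system of $G^0$, we have the following.

* **(T1)** In a unitary factor, each $E_j/L$ is unramified. The factor has at most one ramified index $i$, and then $E_i=L$.
* **(T2)** If $V_j\subset V_0$, then $E_j/F$ is unramified, with at most one exception. An exception occurs only for even orthogonal $G$, and then $E_j/F$ is ramified quadratic. We call such an index *exceptional*.

For (T1), the positive system totally orders each class $C$ of weights with a given wild character and restriction to $K$. An element of $I$ preserving $C$ fixes it pointwise. If $g\in I$ maps $C$ to $-C$, then $-g$ is the unique order-reversing bijection of $C$, which has at most one fixed point. For (T2), use the diagram automorphisms in types B, C and D that preserve the set of weights.

**Lemma 3.** *Up to one additional character when $G$ is symplectic, $\Phi=\bigoplus_j\Phi_j$, where $\Phi_j=\operatorname{Ind}_{E_j}^K\xi_j$ and*
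$$\xi_j(z)=(\vartheta\epsilon)(z/\bar z)\,\mu_j(z),\qquad
\mu_j(z)=\prod_\alpha\chi_\alpha\big(N_{E_jF_\alpha/F_\alpha}z\big)^{\langle\alpha,\lambda^\vee\rangle}.\tag{2}$$
*Here $E_j$ is embedded in $\overline F$ by any $\lambda\in\Lambda_j$, and $\alpha$ runs over the $\operatorname{Gal}(\overline F/E_j)$-orbits of roots with $\langle\alpha,\lambda^\vee\rangle>0$.*

*Proof.* The nonzero weights of the standard representation are the $\lambda^\vee$ with $\lambda|_K=\mathrm{id}$. The parameter permutes the weight lines according to the Galois action. So $\Phi$ has the stated shape, and $\xi_j$ is the character by which $W_E$, for $E=E_j$, acts on the line of weight $\lambda^\vee$.

By base change for $\chi$-data [Sc, §4.2], $\varphi_{S,\vartheta}|_{W_E}$ is the parameter built over $E$ from $(\vartheta\epsilon)\circ N_{E/F}$ and the data $\chi_\alpha\circ N_{EF_\alpha/F_\alpha}$. Over $E$, the roots not orthogonal to $\lambda^\vee$ are asymmetric. We may make their $\chi$-data trivial, provided we multiply the character of $S(E)$ by $s\mapsto\prod_\alpha\chi_\alpha(N_{EF_\alpha/F_\alpha}\alpha(s))$, with $\alpha$ as in (2) [LS, §§2.5, 2.6, 3.3].

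Choose the Borel subgroup so that $\lambda^\vee$ is dominant. The new L-embedding sends $W_E$ to products of pinned automorphisms and elements of the derived group of the Levi subgroup orthogonal to $\lambda^\vee$. These fix the highest weight vector. Hence $\xi_j(z)$ is the value of the new character at $\lambda^\vee(z)$. Finally, $N_{E/F}\lambda^\vee(z)=z/\bar z$. ∎

The invariant form pairs the lines of weights $\pm\lambda^\vee$. So $\xi_j$ is conjugate-self-dual for $E_j/E_j^+$, with the same sign as $\Phi$.

### 2.3. Results used

**(A) General linear groups** [OT, Theorem 1.1 and §4.3]. Let $(E/K,\zeta)$ be an admissible pair. The representation $\pi^{\rm Yu}(E^\times,\zeta)$ of $\mathrm{GL}_K(E)$ has parameter $\operatorname{Ind}_E^K(\zeta\epsilon^{\rm GL}\mu^{\rm GL})$. Here $\epsilon^{\rm GL}$ and $\mu^{\rm GL}$ are given by the table and by (2), for the torus $E^\times\subset\mathrm{GL}_K(E)$. They are tame and depend only on $\zeta|_{1+\mathfrak p_E}$.

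**(B) Reducibility** ([Mœ, Xu1]; see [KMSW, MR, CZ, Is] for non-quasi-split groups). Let $\Psi$ have good parity, and let $\tau$ be the supercuspidal representation of a general linear group over $K$ with parameter $\Psi$. Suppose $\Psi\not\subset\Phi_\pi$. Then the normalized induction $\tau\rtimes\pi$ is reducible, except when $G$ is even orthogonal, $\dim\Psi$ is odd and $\pi$ is not $\mathrm O(V)$-invariant.

**(C) Central characters.** The central character of $\pi$ is the one that Langlands attaches to $\varphi_\pi$. For symplectic groups see [Xu2], or the root number formula of [LR] together with [GGP, §10]. For orthogonal and unitary groups it follows, for example, from [DHKZ, Theorem II] and [FS, Theorem I.9.6].

Beyond the existence of $\varphi_\pi$, the proof of Theorem 1 uses the endoscopic classification only through (B) and (C).

### 2.4. Constituents of $\Phi$

Let $i$ be non-exceptional. Let $E$ be the smallest field between $K$ and $E_i$ such that $\xi_i$ factors through $N_{E_i/E}$. By (T1) and (T2), $E_i/E$ is unramified, and
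$$\Phi_i=\bigoplus_{\xi\circ N_{E_i/E}=\xi_i}\operatorname{Ind}_E^K\xi\tag{3}$$
with every $(E/K,\xi)$ admissible. If $i$ is ramified, then $E=E_i$.

For any index $i$, let $\xi_i'$ be the twist of $\xi_i$ by the unramified character of $E_i^\times$ of order $2$. It has the same sign as $\xi_i$ if $i$ is ramified, and the opposite sign otherwise.

**Lemma 4.**

1. *Let $i$ be unramified and $j\neq i$. No constituent of $\Phi_j$ is an unramified twist of a constituent of $\Phi_i$.*
2. *Let $i$ be ramified and $G$ not odd orthogonal. Then $\Phi_\pi$ is not the representation obtained from $\Phi$ by replacing $\xi_i$ with $\xi_i'$.*

*Proof.* (1) At most two unramified twists of an irreducible representation are conjugate-self-dual. If $E\ne E_i$ in (3), both already occur in $\Phi_i$. If $E=E_i$, they are induced from $\xi_i$ and $\xi_i'$, and only the first has good parity. Now use that $\Phi$ is multiplicity-free.

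(2) Langlands's central character for ${}^Lj_\chi\circ\varphi_\theta$ is $\theta|_{Z(G)(F)}$. To see this, embed $G$ in a group with connected centre and the same derived group, extend $\theta$, and note that the Langlands–Shelstad cochain takes values in the derived group of the dual group.

The representation in (2) comes from $\theta=\vartheta\epsilon\delta$, where $\delta:S(F)\to E_i^1\to\{\pm1\}$ is reduction modulo $\mathfrak p_{E_i}$. Here $\theta(-1)=-\vartheta(-1)$, whereas $-1$ acts on $\pi$ by $\vartheta(-1)$. Apply (C). ∎

## 3. Necessary conditions for reducibility

In this section $(E/K,\xi)$ is an admissible pair such that $\Psi=\operatorname{Ind}_E^K\xi$ has good parity. **We assume $\Psi\not\subset\Phi_\pi$.** Define $\zeta$ by $\xi=\zeta\epsilon^{\rm GL}\mu^{\rm GL}$. By (A), $\tau=\pi^{\rm Yu}(E^\times,\zeta)$ has parameter $\Psi$.

Let $V'=X^+\oplus V\oplus X^-$, where $X^+=Ee_+$ and $X^-$ are dual isotropic spaces. Let $G'$ be the classical group of $V'$. Let $P=MN$ be the stabilizer of $X^+$, so that $M=\mathrm{GL}_K(X^+)\times G$. Write $N^-$ for the opposite unipotent radical and $A\cong\mathbb G_m$ for the split centre of $M$.

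There is a unitary representation $\sigma$ of $G'(F)$ whose normalized Jacquet module has component exactly $\tau\boxtimes\pi$ in the Bernstein block of $\tau\boxtimes\pi$. Indeed, by (B) we can take a proper summand of $\tau\rtimes\pi$. In the case excepted in (B) we take all of $\tau\rtimes\pi$, since the other constituent of its Jacquet module lies in a different block.

### 3.1. A line of covers

Put $S'=\operatorname{Res}_{E/F}\mathbb G_m\times S$ and $\vartheta'=\zeta\boxtimes\vartheta$. Choose a Howe factorization $(\phi_{-1},\dots,\phi_d)$ of $\vartheta'$ in $G'$ [K1, Proposition 3.6.7]; this does not require $S'$ to be elliptic. Let $G'^0\subset\dots\subset G'^d$ be its groups and $r_k$ its depths. The character $\phi=\prod_{k\ge0}\phi_k$ of $G'^0(F)$ is trivial on the image of $G'^0_{\rm sc}(F)$. Put $M^0=M\cap G'^0$.

The building of $S'$ is a line $\mathcal L$ in the building of $G'^0$. Its pointwise stabilizer $M^0_x$ in $M^0(F)$ is compact, and its stabilizer is $E^\times M^0_x$. A uniformizer of $E$ translates $\mathcal L$ by a length that we call the *period*. For $y\in\mathcal L$ put
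$$\mathcal J_y=G'^0_{y,0+}G'^1_{y,r_0/2}\cdots G'^d_{y,r_{d-1}/2},\qquad
\mathcal K^0_y=M_x^0\,G'^0_{y,0},\qquad \mathcal K_y=\mathcal K_y^0\mathcal J_y .$$
Define $\mathcal J_y^+$ like $\mathcal J_y$, with $r_k/2+$ in place of $r_k/2$. The group $\mathcal K_M=\mathcal K_y\cap M$ does not depend on $y$. Order $\mathcal L$ so that $\mathcal K_y\cap N$ increases with $y$.

Restrict the factorization to $M$ and multiply together the characters attached to equal groups. This gives a Howe factorization in $M$, as in [OT, §5.2]. Therefore
$$\tau\boxtimes\pi=\operatorname{c-Ind}_{E^\times\mathcal K_M}^{M(F)}(\kappa_M\otimes\tilde\rho).$$
Here $\kappa_M$ is Yu's Heisenberg–Weil representation, on a space $\mathcal H_M$. The representation $\tilde\rho$ of $E^\times M_x^0$ has depth zero, and the centre of $M^0(F)$ acts on it by $\phi_{-1}$. Its restriction $\rho$ to $M^0_x$ is irreducible. On the parahoric subgroup, $\rho$ contains a constituent of the cuspidal Deligne–Lusztig representation attached to $\phi_{-1}$.

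The type $\rho_M=\kappa_M\otimes\rho$ of $\mathcal K_M$ occurs exactly once in $\tau\boxtimes\pi$. For $\pi$ this follows from irreducibility of the compact induction. For $\tau$ it is a property of maximal simple types ([BK1, §6.2], [OT, Appendix A]).

Let $\mathsf G_y$ be the connected reductive quotient of $G'^0$ at $y$. It has a maximal torus $\mathsf S'$ coming from $S'$, and a Levi subgroup $\mathsf M$ coming from $M^0$. Let $\mathsf N_y$ and $\mathsf N_y^-$ be the finite unipotent groups coming from $N$ and $N^-$. The symplectic space $\mathsf W_y=\mathcal J_y/\mathcal J_y^+$ decomposes along $N^-,M,N$ as
$$\mathsf W_y=\mathsf W_y^-\oplus\mathsf W_M\oplus\mathsf W_y^+ .$$
Call $y$ a *wall* if $\mathsf N_y\neq1$ or $\mathsf W_y^+\ne0$, and *generic* otherwise. Walls form a discrete set. We use two standard facts.

**(Y1)** ([Yu, §§4, 11], [Ge, §2].) Yu's representation $\kappa_y$ of $\mathcal K_y$ is irreducible on $\mathcal J_y$ and acts on $\mathcal H_M\otimes\mathcal H_y$. Here $\mathcal H_y$ is the Heisenberg representation of $\mathsf W_y^-\oplus\mathsf W_y^+$. An element $g\in\mathcal K_y^0$ normalizing $A$ acts by $\phi(g)\,\omega_M(g)\otimes\omega_y(g)$, where $\omega_M$ and $\omega_y$ are the Weil representations.

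Let $v^\pm\in\mathcal H_y$ be unit vectors fixed by $\mathsf W_y^\pm$. Then $|(v^+,v^-)|^2=|\mathsf W_y^+|^{-1}$. The space of $(\mathcal J_y\cap N)$-fixed vectors is $\mathcal H_M\otimes v^+$. On it, $\mathcal K_y\cap N$ acts trivially and $\mathcal K_M$ acts by $\kappa_M\otimes\eta_y$, where
$$\eta_y(m)=\operatorname{sgn}\det\nolimits_{\mathbb F_p}(m\mid\mathsf W_y^+).$$
The same holds for $N^-$ and $v^-$.

**(Y2)** ([KY, §7], [BK2, Theorem 7.9].) For generic $y$, the pair $(\mathcal K_y,\kappa_y\otimes\rho)$ is a cover of $(\mathcal K_M,\rho_M)$. Hence its isotypic space $\mathcal U_y\subset\sigma$ maps isomorphically onto the $\rho_M$-isotypic space $\mathcal U$ of the unnormalized Jacquet module $\sigma_N$.

By our choice of $\sigma$, $\mathcal U\cong\rho_M$ is irreducible. Let $\iota_y:\mathcal U\to\mathcal U_y$ be the inverse isomorphism.

Let $y<y'$ be generic. By the Iwahori decompositions, the orthogonal projection $\mathcal U_y\to\mathcal U_{y'}$ is averaging over $\mathcal K_{y'}\cap N$. So it carries $\iota_y$ to $\iota_{y'}$. Its adjoint $\mathcal U_{y'}\to\mathcal U_y$ is averaging over $\mathcal K_y\cap N^-$. By Schur's lemma their composite is a scalar $c(y,y')>0$. Thus, for $u\in\mathcal U$,
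$$\|\iota_{y'}u\|^2=c(y,y')\|\iota_yu\|^2,\qquad (\iota_{y'}u)_{N^-}=c(y,y')\,(\iota_yu)_{N^-},\tag{4}$$
where a subscript denotes the image in a Jacquet module.

For any $y$, let $y_-<y<y_+$ be nearby generic points. Let $\mathcal V_y=\operatorname{Hom}_{\mathcal J_y}(\kappa_y,\sigma)$, a representation of $\mathcal K_y/\mathcal J_y$. Let $\mathcal V_y^+$ and $\mathcal V_y^-$ be the $\rho\eta_y$-isotypic parts of its $\mathsf N_y$-invariants and $\mathsf N_y^-$-invariants. We have $\mathcal K_{y_+}=(\mathcal K_y\cap N)\mathcal K_M\mathcal J_y^+$, and similarly for $y_-$ with $N^-$. So (Y1) gives
$$\mathcal U_{y_\pm}=\mathcal H_M\otimes v^\pm\otimes\mathcal V_y^\pm\ \subset\ \kappa_y\otimes\mathcal V_y\ \subset\ \sigma.\tag{5}$$
In particular $\mathcal V_y^+\cong\rho\eta_y$. Write $e_{\mathsf N}$ for averaging over a finite group $\mathsf N$. Let $Q_y$ be the scalar by which $|\mathsf N_y|\,e_{\mathsf N_y}e_{\mathsf N_y^-}$ acts on $\mathcal V_y^+$. Then
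$$c(y_-,y_+)=\frac{Q_y}{|\mathsf N_y|\,|\mathsf W_y^+|}.\tag{6}$$

### 3.2. Absolute values

Let $\theta_y$ be the character $\phi_{-1}\eta_y$ of $\mathsf S'(k_F)$. Let $\Delta_y$ be the set of absolute roots $\beta$ of $(\mathsf G_y,\mathsf S')$ with $\theta_y\circ\mathrm{Norm}\circ\beta^\vee=1$. It is stable under its own reflections. By non-singularity it contains no root of $\mathsf M$. Let $n_y=|\Delta_y|/2$, which is the number of its roots that occur in $\mathsf N_y$.

**Proposition 5.**

1. *$\prod_yQ_y=1$, where $y$ runs over the walls modulo the period.*
2. *$Q_y=q^{\pm n_y}$. If $n_y\ne0$, some element of $\mathcal K_y^0$ inverts $A$.*
3. *Any two points with $n_y\neq0$ differ by a multiple of half the period.*

*Proof.* (1) Let $t\in E^\times$ translate $\mathcal L$ forward by one period, and let $y$ be generic. Then $\sigma(t)\iota_y=\iota_{ty}\sigma_N(t)$. On $\mathcal U$, the operator $\sigma_N(t)$ is $\delta_P(t)^{1/2}$ times a unitary operator. By (4), $\delta_P(t)\,c(y,ty)=1$. Also
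$$\delta_P(t)=[\mathcal K_{ty}\cap N:\mathcal K_y\cap N]=\prod_{y<z<ty}|\mathsf N_z|\,|\mathsf W_z^+| .$$
Now apply (6).

(2) We can compute $Q_y$ in the Harish-Chandra induction to $\mathsf G_y(k_F)$ of a constituent of $\pm R_{\mathsf S'}^{\mathsf M}(\theta_y)$. After a regular embedding, we may assume that $\mathsf G_y$ has connected centre. Then $\pm R_{\mathsf S'}^{\mathsf M}(\theta_y)$ is irreducible and cuspidal. Its induction $\pm R_{\mathsf S'}^{\mathsf G_y}(\theta_y)$ has at most two constituents, because $\mathsf M$ is a maximal Levi subgroup or all of $\mathsf G_y$.

Suppose $n_y=0$. The induction is irreducible [DL], so only the trivial parabolic double coset supports an intertwining operator. In $\sum_{n\in\mathsf N_y^-}e_{\mathsf N_y}ne_{\mathsf N_y}$ only $n=1$ contributes, and $Q_y=1$.

Suppose $n_y\neq0$. Under Lusztig's Jordan decomposition [Lu], the constituents correspond to the trivial and Steinberg characters of a group with $n_y$ positive roots. So their degrees have ratio $q^{n_y}$. The normalized generator of the Hecke algebra then has eigenvalues $q^{n_y/2}$ and $-q^{-n_y/2}$ [HL], and its square is $|\mathsf N_y|e_{\mathsf N_y}e_{\mathsf N_y^-}e_{\mathsf N_y}$. The relative Weyl group element supporting this generator lifts to an element of $G'^0_{y,0}$ that inverts $A$.

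(3) An element $w\in\mathcal K_y^0$ inverting $A$ acts on $\mathcal L$ as the reflection in $y$. Let $w'$ be such an element for $y'$. Then $w'w^{-1}\in E^\times M_x^0$ translates $\mathcal L$ by $2(y'-y)$. ∎

### 3.3. Signs

Let $w\in\mathcal K_y^0$ invert $A$. Define a number $\gamma_y(w)$ of modulus one, and an operator $B_y(w)$ on the space of $\rho$, by
$$\gamma_y(w)\sim(\omega_y(w)v^+,v^+),\qquad B_y(w)=\sum_n(\rho\eta_y)(m(n)).$$
The sum runs over those $n\in\mathsf N_y^-$ that lie in $\mathsf N_y\,m(n)\,w\,\mathsf N_y$ for some $m(n)$ in the image of $M_x^0$.

**Proposition 6.** *Suppose $n_y\ne0$, and let $y'$ lie half a period from $y$. Then $n_{y'}\neq0$. For any $w\in\mathcal K_y^0$ and $w'\in\mathcal K_{y'}^0$ inverting $A$, the operators $B_y(w)$ and $B_{y'}(w')$ are invertible, and*
$$\tilde\rho(w'w^{-1})\sim-\,\gamma_{y'}(w')\,\gamma_y(w)^{-1}\,B_{y'}(w')^{-1}B_y(w).\tag{7}$$

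*Proof.* By Proposition 5, $Q_{y'}=Q_y^{-1}\neq1$. Hence $(Q_y-1)(Q_{y'}-1)<0$.

Let $T$ be the restriction of $e_{\mathsf N_y}w$ to $\mathcal V_y^+$. For $v\in\mathcal V_y^+$, expand $Q_yv=\sum_{n\in\mathsf N_y^-}e_{\mathsf N_y}nv$ by parabolic double cosets. By cuspidality, only the cosets of $1$ and $w$ contribute. So
$$(Q_y-1)v=\sum_nm(n)\,Tv .$$
The image of $T$ is isotypic for $M_x^0$, and $Q_y\ne1$. So $T$ preserves $\mathcal V_y^+$, and $B_y(w)T=Q_y-1$. Likewise $B_{y'}(w')T'=Q_{y'}-1$.

For generic $z$, define $\mathcal A(w):\mathcal U\to\sigma_N$ by $u\mapsto(\sigma(w)\iota_zu)_N$. This vector depends only on $(\iota_zu)_{N^-}$. By (4), $\mathcal A(w)$ is therefore independent of $z$ up to a positive scalar. Consequently $\mathcal A(w')\sim\sigma_N(t)\mathcal A(w)$, where $t=w'w^{-1}$.

To compute $\mathcal A(w)$, take $z=y_+$ and average over $\mathcal K_y\cap N$. Averaging does not change the image in $\sigma_N$. By (Y1) and (5),
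$$\mathcal A(w)\sim\gamma_y(w)\,\phi(w)\,\omega_M(w)\otimes T .$$
The same formula holds for $w'$ at $y'$, with the same representation $\omega_M$ of $\mathrm{Sp}(\mathsf W_M)$. On $\mathcal U$ we have $\sigma_N(t)\sim\phi(t)\omega_M(t)\otimes\tilde\rho(t)$. Cancelling $\phi\,\omega_M$ gives
$$\tilde\rho(t)\sim\gamma_{y'}(w')\gamma_y(w)^{-1}T'T^{-1},$$
which is (7). ∎

## 4. Unramified indices

**Proposition 7.** *If $i$ is unramified, every constituent $\Psi=\operatorname{Ind}_E^K\xi$ in (3) occurs in $\Phi_\pi$.*

Suppose not, and apply §3. Let $\Lambda_X=\operatorname{Hom}_F(E,\overline F)$ be the set of weights of $S'$ on $X^+$. Write $\underline\nu$ for the restriction of a weight $\nu$ to $\mathsf S'$. Weights in one $I$-orbit have the same restriction, and weights of ramified index restrict to zero. So the roots of $\mathsf S'$ in $\mathsf N_y$ have the forms
$$\underline f-\underline\nu,\qquad\underline f+\underline f',\qquad\underline f,\qquad2\underline f,\tag{8}$$
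where $f,f'\in\Lambda_X$ and $\nu$ has unramified index.

**Lemma 8.** *Let $\beta=\underline f-\underline\nu$ be a root of $\mathsf G_y$, coming from a root $f-\nu$ of $G'^0$ with $\nu\in\Lambda_j$ and $j$ unramified. Then $\beta\in\Delta_y$ if and only if $\xi\circ f^{-1}$ and $\xi_j\circ\nu^{-1}$ agree on inertia.*

*Proof.* The two characters agree on $P_F$. Their fields are unramified over the field of definition of this wild character. So they have the same inertia group, and $e(E/K)=e(E_j/K)$.

For a weight $\lambda$ put $b_\lambda=\sum_{\lambda'\in I\lambda}\lambda'^\vee$. Then $\beta^\vee=b_f-b_\nu$. Fix a sufficiently large finite unramified extension $F_1/F$, and let $u$ range over its Teichmüller units. For a character $\theta$ of $S'(F)_0$ and $b\in X_*(S')^I$, put $\theta[b](u)=\theta(N_{F_1/F}b(u))$. For a character $\mu$ of $E_j^\times$, put $\mu[\nu](u)=\mu(\nu^{-1}N_{F_1\nu(E_j)/\nu(E_j)}u)$, and similarly for $E$ and $f$. It suffices to prove
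$$\theta_y[\beta^\vee]=\xi[f]\,\xi_j[\nu]^{-1}.\tag{9}$$

Since $\beta^\vee$ lies in the coroot lattice of $G'^0$, we have $\phi_{-1}[\beta^\vee]=\vartheta'[\beta^\vee]$. Put $\epsilon^M=\epsilon^{\rm GL}\boxtimes\epsilon$. By (2) and the definition of $\zeta$,
$$\xi[f]=(\vartheta'\epsilon^M)[b_f]\,\mu^{\rm GL}[f],\qquad
\xi_j[\nu]=(\vartheta'\epsilon^M)[b_\nu]\,\mu_j[\nu].$$
So (9) follows from the next two claims.

*Claim 1: $\mu^{\rm GL}[f]=\mu_j[\nu]$.* Only ramified roots contribute to (2) on units. Since $-\nu\notin I\nu$, a ramified root with $\langle\alpha,\nu^\vee\rangle>0$ has the form $\nu-\nu'$, where an element of $I$ exchanges $\nu$ and $\nu'$. Inertia acts on $I\nu$ through a cyclic group. So there is exactly one such root if $e(E_j/K)$ is even, and none otherwise. For this root, $\nu(E_j)$ is an unramified extension of $F_\alpha$. Hence $\mu_j[\nu]=\operatorname{sgn}^{e(E_j/K)-1}$. The same argument gives $\mu^{\rm GL}[f]=\operatorname{sgn}^{e(E/K)-1}$.

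*Claim 2: $(\epsilon^M\eta_y)[b_f]=(\epsilon^M\eta_y)[b_\nu]$.* Let $\mathcal R_y$ be the set of roots of $G'$ with $0<r_\alpha/2\in\operatorname{ord}_y\alpha$. On $S'(F)_0$, the character $\epsilon^M\eta_y$ is the product of the sign characters in the first two rows of the table, over all orbits in $\mathcal R_y$. The orbits in $M$ give $\epsilon^M$, and the others give $\eta_y$.

Norm maps of finite fields, and the map $z\mapsto z/\bar z$ onto a norm-one group, pull $\operatorname{sgn}$ back to $\operatorname{sgn}$. Therefore
$$(\epsilon^M\eta_y)[b]=\operatorname{sgn}^{\,m(b)},\qquad
m(b)=\sum_{\alpha\in\mathcal R_y/(I\times\{\pm1\})}\langle\alpha,b\rangle\pmod 2 .$$
The reflection in $\beta$ lifts to an element of $G'^0(F^{\rm ur})$ that fixes $y$ and normalizes $S'$. This element commutes with $I$, preserves $\mathcal R_y$, and exchanges $b_f$ and $b_\nu$. So $m(b_f)=m(b_\nu)$. ∎

*Proof of Proposition 7.* A point $y\in\mathcal L$ is a self-dual additive norm on $V'$. It has the form $\operatorname{val}+c_X(y)$ on $X^+\cong E$, and $\operatorname{val}+c_j$ on $V_j\cong E_j$. By [Le],
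$$\operatorname{ord}_y(f-\nu)=c_X(y)-c_j+\operatorname{val}(F_{f-\nu}^\times)\qquad(\nu\in\Lambda_j).$$
Let $y_0$ be the point with $c_X(y_0)=c_i$. Put $f_E=[k_E:k_F]$, the number of $I$-orbits in $\Lambda_X$.

We first show $n_{y_0}>f_E$. For $\lambda\in\Lambda_i$, let $f_\lambda\in\Lambda_X$ be its restriction to $E$. By Lemma 8, $\Delta_{y_0}$ contains the $[E_i:E]f_E$ roots $\underline{f_\lambda}-\underline\lambda$. This suffices if $E\neq E_i$. If $E=E_i$, reflect $\underline{f_\lambda}-\underline\lambda$ in $\underline{f_{-\lambda}}+\underline\lambda$. This gives the further root $\underline{f_\lambda}+\underline{f_{-\lambda}}\in\Delta_{y_0}$.

Next let $y\not\equiv y_0$ modulo the period. We show $n_y\le f_E$. Suppose $\Delta_y$ contains a root of the first form in (8). Lemma 8 and Lemma 4(1) force $j=i$. Then $0\in\operatorname{ord}_y(f-\nu)$ forces $y\equiv y_0$, a contradiction.

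So only the other three forms occur. Two distinct such roots of $\Delta_y$ cannot involve the same $\underline f$. Indeed, $\Delta_y$ is reduced, and otherwise reflecting one in the other would produce a root of $\mathsf M$. Hence $n_y\le f_E$.

By Proposition 5(2) and (3), $\prod_yQ_y=q^{\pm n_{y_0}\pm n}$ for some $0\le n<n_{y_0}$. This contradicts Proposition 5(1). ∎

## 5. Ramified indices

### 5.1. Two computations over finite fields

**Lemma 9.** *Let $\mathsf T\subset\mathrm{Sp}_{2n}$ be an anisotropic maximal torus over a finite field of odd order $q_1$. Suppose it is a product of $l$ norm-one tori, and let $\mathcal Q$ be its Green function. Put $t_{v,b}(u)=u+b^{-1}\langle u,v\rangle v$. For every $b\ne0$,*
$$\sum_v\mathcal Q(t_{v,b})=(-1)^lq_1^{\,n}\,\mathcal Q(1).$$

*Proof.* All nontrivial transvections are conjugate under similitudes, so $\mathcal Q$ is constant on them. For odd $q_1$, this value and $\mathcal Q(1)$ are polynomials in $q_1$ depending only on the type of $\mathsf T$ ([Sh]; see [GM, §2.8]). So we may assume that the characteristic is large.

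Let $\psi_1$ be a nontrivial additive character and let $Y\in\operatorname{Lie}\mathsf T$ be rational and regular. By Kazhdan's theorem [Kz], for nilpotent $Z$ the ratio $\mathcal Q(\exp Z)/\mathcal Q(1)$ is the average of $\psi_1(\operatorname{tr}Y'Z)$ over the conjugates $Y'$ of $Y$. Summing over $v$ gives
$$\sum_v\psi_1(b^{-1}\langle Yv,v\rangle).$$
This is a product of $l$ Gauss sums of anisotropic binary forms, over fields of orders $q_1^{n_j}$ with $\sum n_j=n$. The $j$th factor is $-q_1^{n_j}$. ∎

Now let $\mathsf W=\mathsf W^+\oplus\mathsf W^-$ be a polarized symplectic space over $k_F$. Normalize its Heisenberg operators by $[u][u']=\psi(\tfrac12\langle u,u'\rangle)[u+u']$. Let $w\in\mathrm{Sp}(\mathsf W)$ exchange $\mathsf W^+$ and $\mathsf W^-$, and define $\gamma(w)$ as in §3.3.

**Lemma 10.**

1. *If $w^2=1$, then $\gamma(w)=(-1)^{(|\mathsf W^+|^{1/2}-1)/2}$.*
2. *If $w^2=-1$, then $\gamma(w)\sim\sum_{u\in\mathsf W^+}\psi(\tfrac12\langle wu,u\rangle)$.*

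*Proof.* (1) The space $\mathsf W^+$ is the graph of an anti-isometry between the two eigenspaces of $w$. So $v^+$ is a multiple of the identity tensor in the product of their mutually dual Heisenberg representations. Hence $\gamma(w)$ is the sign of the trace of $-1$ in the Weil representation of a space of order $|\mathsf W^+|=p^{2n}$. That trace is $(-1)^{(p^n-1)/2}$.

(2) Let $n$ fix $\mathsf W^-$ pointwise and send $u\in\mathsf W^+$ to $u+wu$. Then $n$ is symplectic, and $n=n_1wn_2$ with $n_1,n_2$ fixing $\mathsf W^+$ pointwise. So $\gamma(w)\sim(\omega(n)v^+,v^+)$. The vectors $[u]v^-$, for $u\in\mathsf W^+$, form an orthonormal basis, and their sum is proportional to $v^+$. Finally,
$$\omega(n)[u]v^-=[u+wu]v^-=\psi(\tfrac12\langle wu,u\rangle)\,[u]v^- .\qquad∎$$

### 5.2. The sign condition made explicit

Let $i$ be ramified and non-exceptional. Put $E=E_i$, and let $\xi\in\{\xi_i,\xi_i'\}$. We use the groups and characters of §3. Their definitions do not require the hypothesis $\Psi\not\subset\Phi_\pi$.

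Let $\mathrm U(V^{(i)},H)$ be the factor of $G^0$ with $V_i\subset V^{(i)}$. By (T1), $H$ is a Hermitian form over $E$; we take it linear in the first variable. Scale it so that $H(v_i,v_i)=1$ for a generator $v_i$ of $V_i$. The corresponding factor of $G'^0$ is the unitary group of $Ee_+\oplus V^{(i)}\oplus Ee_-$, where $X^-=Ee_-$ and $H(e_+,e_-)=1$.

Choose a uniformizer $t$ of $E$ with $\bar t=-t$. Shift the additive norms so that $v_i$ has level $0$. At $x$, the space $V^{(i)}$ has two residual spaces over $k_E$:

* an orthogonal space $\mathsf V$ at level $0$, with form $H$;
* a symplectic space $\mathsf V'$ at level $-\frac12\operatorname{val}t$, with form $tH$.

The space $V_i$ contributes a line to $\mathsf V$. Every other $V_j\subset V^{(i)}$ contributes an even-dimensional space to exactly one of $\mathsf V$ and $\mathsf V'$. Let $l$ and $l'$ be the numbers of indices $j\ne i$ of these two kinds. Let $s_i\in S(F)$ be $-1$ on $V_i$ and $1$ on its orthogonal complement.

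For $z\in E^\times$, let $w_z$ be the identity on $V$ and satisfy $w_ze_-=ze_+$ and $w_ze_+=\bar z^{-1}e_-$. Put
$$w=w_{-2},\qquad w'=w_{-2t}=tw .$$
Let $y$ and $y'$ be the points of $\mathcal L$ where $e_+$ has level $0$ and $-\frac12\operatorname{val}t$ respectively. They are half a period apart. The elements $ws_i$ and $w'$ have determinant one over $E$, and they fix $y$ and $y'$ respectively. So $w\in\mathcal K_y^0$ and $w'\in\mathcal K_{y'}^0$. Define
$$D(\xi)=(-1)^{l+l'}\,\zeta(t)\,\vartheta(s_i)\,\eta_y(s_i)\,\gamma_y(w)\,\gamma_{y'}(w')^{-1}.$$
Replacing $\xi_i$ by $\xi_i'$ changes only the sign of $\zeta(t)$. So $D(\xi_i')=-D(\xi_i)$.

**Proposition 11.** *If $\operatorname{Ind}_E^K\xi\not\subset\Phi_\pi$, then $D(\xi)=-1$.*

*Proof.* **Step 1: Proposition 6 applies.** The Teichmüller units of $E$ lie in $E^+$. So $\xi$ has order at most two on them, as do $\epsilon^{\rm GL}$, $\mu^{\rm GL}$ and $\eta_y$. They have determinant one in the unitary factor, so $\phi$ is trivial on them. Thus $\theta_y^2=1$ on $k_E^\times$.

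The group $\mathsf G_y$ has as a factor the odd special orthogonal group of $k_Ee_+\oplus\mathsf V\oplus k_Ee_-$. The short root given by the weight of $e_+$ has coroot $u\mapsto u^2$. Hence $n_y\ne0$.

**Step 2: the representation $\rho$.** We claim that $\rho$ restricts to a multiple of an irreducible Deligne–Lusztig representation on each of $\mathrm{SO}(\mathsf V)$ and $\mathrm{Sp}(\mathsf V')$. The group $M_x^0$ acts on both by inner automorphisms, so only irreducibility is in question. For $\mathrm{SO}(\mathsf V)$ it follows from non-singularity, since the centre is trivial.

For $\mathrm{Sp}(\mathsf V')$ it can fail only if $\phi_{-1}^2=1$ on some factor $k_{E_j}^1$. Suppose this happens. Since $\phi$ factors through the determinant on $\mathrm U(V^{(i)})$, formula (2) shows that $\xi_j$ is $\operatorname{Gal}(E_j/E)$-invariant on units. As $E_j/E$ is unramified, $\xi_j$ is invariant.

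Then $\Phi_j$ has at least two constituents of good parity, induced from characters of $E^\times$ that agree with $\xi_i$ on $1+\mathfrak p_E$. The stabilizer of this wild character is $W_E$. So these characters are conjugate-self-dual with the sign of $\xi_i$, and they agree with $\xi_i$ on $(E^+)^\times$ too. They must be $\xi_i$ and $\xi_i'$. This contradicts the multiplicity-freeness of $\Phi$.

**Step 3: the operators $B$.** An element $n\in N^-$ of the unitary factor is given by
$$e_+\mapsto e_++v+be_-,\qquad u\mapsto u-H(u,v)e_-,\qquad e_-\mapsto e_- ,$$
where $u,v\in V^{(i)}$ and $b+\bar b+H(v,v)=0$. If $b\ne0$, then $n\in N\,w_{1/\bar b}\,g\,N$, where
$$g(u)=u+b^{-1}H(u,v)v .$$

At $y$, reduction gives $v\in\mathsf V$ and $b=-H(v,v)/2$. So $g$ is the reflection $r_v$, and
$$B_y(w)=\sum_{v\in\mathsf V,\ H(v,v)\neq0}(\rho\eta_y)\big(H(v,v)^{-1},r_v\big).$$
This commutes with $M_x^0$, so it is a scalar. We find its sign by taking traces.

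The element $-1\in\mathrm O(\mathsf V)$ comes from $S(F)$ and acts on $\rho$ by $\phi_{-1}$. Indeed, it is the product of the central elements $-1$ of $\mathrm U(V^{(i)})$ and $\mathrm{Sp}(\mathsf V')$. The element $-r_v\in\mathrm{SO}(\mathsf V)$ is conjugate into the torus only if $H(v,v)$ is a square. In that case its only conjugate in the torus is $-r_{v_i}$. Its connected centralizer is an even special orthogonal group, which is split exactly when $l$ is even. Since $r_{v_i}$ is the image of $s_i$, the Deligne–Lusztig character formula gives
$$B_y(w)\sim(-1)^l\,\phi_{-1}(s_i)\,\eta_y(s_i).$$

At $y'$, reduction gives an arbitrary $v\in\mathsf V'$ and an arbitrary $b_1=tb\bmod\mathfrak p_E$. Hence
$$B_{y'}(w')=\sum_{b_1\in k_E^\times}\ \sum_{v\in\mathsf V'}(\rho\eta_{y'})\big((2b_1)^{-1},t_{v,b_1}\big).$$
This is again a scalar. By Step 2 and Lemma 9, it is a positive multiple of $(-1)^{l'}\sum_{b_1}\theta_{y'}(b_1)$. It is nonzero by Proposition 6. So $B_{y'}(w')\sim(-1)^{l'}$.

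**Step 4.** The element $t=w'w^{-1}$ is central in $M^0$, so $\tilde\rho(t)=\phi_{-1}(t)$. The element $ts_i$ has determinant $-t/\bar t=1$. Therefore $\phi_{-1}(ts_i)=\vartheta'(ts_i)=\zeta(t)\vartheta(s_i)$. Substituting in (7) gives $D(\xi)\sim-1$, and $|D(\xi)|=1$. ∎

### 5.3. Independence of the other factors

Let $G_i$ be the classical group of $V_i$. Let $(S_i,\vartheta_i)$ be the factor of $(S,\vartheta)$ with $S_i(F)=E^1$. By (T1), $G_i^0=S_i$. So this pair is non-singular, and its parameter is discrete by (3). Let $D_i$ be the number $D(\xi_i)$ formed for $(G_i,S_i,\vartheta_i)$, using the character (2) for that pair and the same $t$ and $v_i$.

**Proposition 12.** $D(\xi_i)=D_i$.

*Proof.* Since $t/\bar t=-1$, formula (2) gives
$$D(\xi_i)=(-1)^{l+l'}\,(\epsilon^{\rm GL}\mu^{\rm GL})(t)^{-1}\,\epsilon(s_i)\,\mu_i(t)\,\eta_y(s_i)\,\frac{\gamma_y(w)}{\gamma_{y'}(w')}.\tag{10}$$
Apart from the initial sign, each factor is a product over orbits of roots.

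Put $V_i'=Ee_+\oplus V_i\oplus Ee_-$, and let $V^\perp$ be its orthogonal complement in $V'$. Then
$$\mathfrak g'=\mathfrak g(V_i')\oplus\mathfrak g(V^\perp)\oplus(V_i'\otimes_E\mathcal Y),\qquad\mathcal Y=\operatorname{Hom}_K(V^\perp,E).$$
The first summand contributes exactly $D_i$ to (10). Indeed, its contribution depends only on the root spaces, their filtrations and the invariants $r_\alpha,a_\alpha$. These are the same for $G$ and for $G_i$. The second summand contributes $1$. The third does not contribute to $\eta_y(s_i)$, since $s_i$ acts trivially on $e_+\otimes\mathcal Y$.

The third summand decomposes according to the $\Gamma\times\{\pm1\}$-orbits $O$ of roots $\alpha=\lambda-\nu$ of $G$, where $\lambda\in\Lambda_i$ and $\nu$ is a weight of $V^\perp$, possibly zero. Write $\mathcal Y=\bigoplus_O\mathcal Y_O$, and embed $E$ in $F_\alpha$ by $\lambda$. We have $\alpha(s_i)=-1$ and $\langle\alpha,\lambda^\vee\rangle=1$. So $O$ contributes
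$$d_O=\epsilon_O(s_i)\,\chi_\alpha(t)\,\gamma_O/\gamma'_O ,$$
where $\gamma_O$ and $\gamma_O'$ are the corresponding factors of $\gamma_y(w)$ and $\gamma_{y'}(w')$.

There are $l+l'$ orbits with $r_\alpha=0$, one for each $j\ne i$ with $V_j\subset V^{(i)}$. For these, $F_\alpha\cong E_j$ is unramified over $E$, and $\alpha$ is symmetric unramified. So $d_O=\chi_\alpha(t)=-1$. These orbits cancel the initial sign in (10).

It remains to prove $d_O=1$ when $r=r_\alpha>0$. Define $m,m'\in\{0,1\}$ by
$$m=1\iff \tfrac r2\in\operatorname{ord}_x\alpha,\qquad
m'=1\iff\tfrac r2+\tfrac12\operatorname{val}t\in\operatorname{ord}_x\alpha .$$
Consider the map $e_+\otimes C\mapsto Y=v_i\otimes C$, for $C\in\mathcal Y_O$. It identifies the $O$-parts of $\mathsf W_y^+$ and $\mathsf W_{y'}^+$ with the graded pieces of $v_i\otimes\mathcal Y_O\subset\mathfrak g$ at these two levels. On $e_\pm\otimes\mathcal Y$ we have $w^2=1$ and $w'^2=-1$. So Lemma 10(1) computes $\gamma_O$, and Lemma 10(2) computes $\gamma'_O$.

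Yu's symplectic form is the reduction of $\langle Z,Z'\rangle=\Xi([Z,Z'])$. Here $\Xi$ is the generic element attached to the character $\phi_k$ of depth $r$, and we may take $a_\alpha=\Xi(d\alpha^\vee(1))$. This form is invariant under $\mathrm U(V_i',H)\subset G'^0$. Every invariant $F$-bilinear form on $V_i'$ is $\operatorname{Tr}_{E/F}(aH)$ for some $a\in E$. So $\langle v\otimes C,v'\otimes C\rangle$ depends on $v,v'$ only through $H(v,v')$. Since $w'e_+=(2t)^{-1}e_-$, the quadratic form in Lemma 10(2) is
$$\mathsf q(Y)=\tfrac12\big\langle(2t)^{-1}v_i\otimes C,\ v_i\otimes C\big\rangle .$$

Suppose $\alpha$ is symmetric. The involution of $F_\alpha/F_{\pm\alpha}$ negates both $t$ and $a_\alpha$. If $Y_\alpha$ is the $\alpha$-component of $Y$, we therefore get
$$\mathsf q(Y)=\operatorname{Tr}_{F_{\pm\alpha}/F}\Big(\frac{a_\alpha\,c(Y_\alpha)}{2t}\Big),\qquad c(uY_\alpha)=u\bar u\,c(Y_\alpha).\tag{11}$$
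Also $\operatorname{ord}_x\alpha=-\operatorname{ord}_x\alpha$, and $r\in\operatorname{val}(F_\alpha^\times)$. So $\operatorname{ord}_x\alpha$ and $r/2$ both define classes in the group $\frac12\operatorname{val}(F_\alpha^\times)/\operatorname{val}(F_\alpha^\times)$ of order two. It follows that
$$m+m'\equiv e(F_\alpha/E)\pmod 2.\tag{12}$$

There are three cases.

*Asymmetric $\alpha$.* The form $\mathsf q$ is hyperbolic, with isotropic summands belonging to $\Gamma\alpha$ and $-\Gamma\alpha$. So $\gamma_O'=1$. Lemma 10(1) gives $\gamma_O=\operatorname{sgn}_{k_{F_\alpha}^\times}(-1)^m=\epsilon_O(s_i)$. Since $\chi_\alpha=1$, we get $d_O=1$.

*Unramified $\alpha$.* Put $q_1=|k_{F_{\pm\alpha}}|$. Then
$$\epsilon_O(s_i)=(-1)^{m(q_1+1)/2},\qquad\gamma_O=(-1)^{m(q_1-1)/2},$$
and their product is $(-1)^m$. If $m'=1$, then by (11) the Gauss sum of $\mathsf q$ is that of an anisotropic binary form over $k_{F_{\pm\alpha}}$. So $\gamma_O'=(-1)^{m'}$. Finally $\chi_\alpha(t)=(-1)^{e(F_\alpha/E)}$. By (12), $d_O=1$.

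*Ramified $\alpha$.* Nonzero elements of $F_\alpha$ negated by the involution have odd normalized valuation. Applied to $t$, this shows that $e(F_\alpha/E)$ is odd. If $m$ were $1$, a vector $Y_\alpha$ of level $r/2$ would make $a_\alpha c(Y_\alpha)$ a unit negated by the involution, which is impossible. So $m=0$, $\gamma_O=1$ and $m'=1$.

Take $Y_\alpha$ of level $(r+\operatorname{val}t)/2$, and put $c=c(Y_\alpha)$. Then $a_\alpha c/2t$ is a unit, and $\chi_\alpha=\operatorname{sgn}$ on units. By (11) and (1),
$$\gamma_O'=\chi_\alpha\Big(\frac{2t}{a_\alpha c}\Big)\chi_\alpha(2a_\alpha)=\chi_\alpha(4t/c)=\chi_\alpha(t)\,\mathfrak f(\alpha).$$
Since $\epsilon_O(s_i)=\mathfrak f(\alpha)$, again $d_O=1$. ∎

**Proposition 13.** *If $i$ is ramified and non-exceptional, then $\Phi_i\subset\Phi_\pi$.*

*Proof.* First take $G=G_i$. This group is never odd orthogonal, because $[E:F]$ is even. Suppose $\operatorname{Ind}_E^K\xi_i'$ occurred in $\Phi_\pi$. By dimension, and by the determinant in the symplectic case, $\Phi_\pi$ would be the representation excluded by Lemma 4(2). So it does not occur. Proposition 11 gives $D(\xi_i')=-1$, that is, $D_i=1$.

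For general $G$, Proposition 12 now gives $D(\xi_i)=1$. By Proposition 11, $\Phi_i\subset\Phi_\pi$. ∎

## 6. Proofs of the main results

*Proof of Theorem 1.* The representation $\Phi$ is multiplicity-free. By Propositions 7 and 13, $\Phi_\pi$ contains the sum of the $\Phi_j$ over all non-exceptional $j$. If there is no exceptional index, we are done by dimension. In the symplectic case, the remaining character is fixed by $\det\Phi=\det\Phi_\pi=1$.

Suppose $i$ is exceptional. Then $G$ is even orthogonal and $E_i/F$ is ramified quadratic. The character $\xi_i$ is tame and trivial on $F^\times$. So $\xi_i$ and $\xi_i'$ are the two characters $\omega\circ N_{E_i/F}$, where $\omega$ is unramified and $\omega^2=1$.

We claim that one of these two characters $\omega$ occurs in $\Phi_\pi$. Suppose not, and apply §3 to both pairs $(E,\xi)=(F,\omega)$, with the same $\phi_0,\dots,\phi_d$.

By (T2), both residual quadratic spaces of $V_0$ have odd dimension. Choose $y$ so that $X^+\oplus X^-$ adds a hyperbolic plane to one of them. The short root given by the weight of $e_+$ has coroot $u\mapsto u^2$. The characters $\zeta$, $\phi$ and $\eta_y$ are trivial on squares in $\mathcal O_F^\times$; for $\phi$ this holds because squares have trivial spinor norm. So $n_y\neq0$, and (7) holds for both choices of $\omega$.

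The right side of (7) does not depend on $\omega$. The left side changes sign with $\omega$, because $w'w^{-1}$ translates $\mathcal L$ by one period. This contradiction proves the claim.

The complement of $\bigoplus_{j\ne i}\Phi_j$ in $\Phi_\pi$ has dimension two. It contains some $\omega$, and its determinant is $\det\Phi_i$, the quadratic character of $E_i/F$. So it is $\operatorname{Ind}_{E_i}^F\xi_i$ or $\operatorname{Ind}_{E_i}^F\xi_i'$. Lemma 4(2) excludes the second. ∎

*Proof of Corollary 2.* (1) By Theorem 1, Kaletha's packet is contained in the classical one. Both are in bijection with the irreducible representations of $Z_{\widehat G}(\varphi)/Z(\widehat G)^\Gamma$ [K1, K2, Ar, Mok]. So they are equal.

(2) By [DHKZ, Theorem II], the Fargues–Scholze parameter $\varphi^{\rm FS}_\pi$ is the semisimplification of $\varphi_\pi$, up to $\mathrm O_{2n}(\mathbb C)$-conjugacy for $\mathrm{SO}_{2n}$. Theorem 1 therefore gives everything but the last assertion.

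Let $G=\mathrm{SO}_{2n}$ and $p>n$, and suppose $\varphi_\pi^{\rm FS}=g\varphi g^{-1}$ with $\det g=-1$. By [CF], the two restrictions to $I$ are $\mathrm{SO}_{2n}(\mathbb C)$-conjugate. So the centralizer of $\varphi(I)$ in $\mathrm O_{2n}(\mathbb C)$ contains an element of determinant $-1$. Hence $\Phi|_I$ has a self-dual irreducible constituent of odd dimension.

Since $p$ is odd, $P_F$ has no nontrivial self-dual irreducible representation. So this constituent is a tame character of order at most two. Its isotypic space is $W_F$-stable, and $W_F$ acts on it through an abelian quotient. Thus $\Phi$ contains a character, which is orthogonal by discreteness. The reflection in its line centralizes $\varphi$. Multiplying $g$ by this reflection gives an element of $\mathrm{SO}_{2n}(\mathbb C)$ that conjugates $\varphi$ to $\varphi_\pi^{\rm FS}$. ∎
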